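# A NON-HILBERTIAN SPACE ALL OF WHOSE SUBSPACES HAVE LOCAL UNCONDITIONAL STRUCTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a reflexive Banach space $X$ with a symmetric basis, not isomorphic to $\ell_2$, such that every closed subspace of $X$ is isomorphic to a complemented subspace of $X$. In particular, every subspace of $X$ has local unconditional structure in the sense of Gordon and Lewis. This gives a negative answer to the question whether that property characterizes Hilbert space. We also show that $X\oplus Y$ is isomorphic to $X$ for every subspace $Y$, and that every subspace is either isomorphic to $X$ or asymptotically Hilbertian.

## Introduction

Given an increasing sequence $(L_s)_{s\ge0}$ of positive integers, consider on $c_{00}$ the norm
$$\|x\|=\inf\Big\{\Big(\sum_s2^s\big(|f_s|^2+L_s^{-2}\|f_s\|_1^2\big)\Big)^{1/2}:\ x=\sum_s f_s\Big\}.\tag{1}$$
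Here $|\cdot|$ is the Euclidean norm, and the infimum is over finite sums in $c_{00}$. Roughly speaking, a Euclidean unit vector spread over $L_s^2$ coordinates has norm $2^{s/2}$. Norms of this kind go back to the interpolation constructions of Davis, Figiel, Johnson and Pełczyński ([4]) and of Davis ([3]). We study the subspaces of the completion $X$ when $(L_s)$ increases very fast.

A Banach space $Y$ has *local unconditional structure* (l.u.st., [5]) if there is a constant $C$ with the following property. For every finite dimensional $E\subset Y$, the inclusion $E\to Y$ factors through a finite dimensional space with a 1-unconditional basis, and the product of the norms of the two factors is at most $C$. Every complemented subspace of a space with an unconditional basis has l.u.st.

A long-standing question asks whether a space all of whose subspaces have l.u.st. must be isomorphic to a Hilbert space. It is usually posed together with the same question for unconditional bases, and the known results pointed to a positive answer. Komorowski and Tomczak-Jaegermann proved that a space with an unconditional basis and finite cotype contains either $\ell_2$ or a subspace without l.u.st. ([8]). This was one of the two ingredients in the solution of the homogeneous space problem. They later showed that $\ell_2(Z)$ has a subspace without l.u.st. whenever $Z$ is not isomorphic to a Hilbert space ([9]).

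The search for counterexamples was directed at weak Hilbert spaces. Argyros, Deliyanni, Kutzarova and Manoussakis obtained new spaces of this class by 2-convexifying modified mixed Tsirelson spaces ([2]). Androulakis, Casazza and Kutzarova derived $\ell_2$-saturated examples from these ([1]). They describe the question above as a major open one, and suggest that a counterexample would probably be a weak Hilbert space.

We answer the question for l.u.st. in the negative. Like a mixed Tsirelson norm, (1) combines a sequence of weights with a lacunary sequence of sizes. However, it involves no iteration, and $X$ is not a weak Hilbert space.

**Theorem.** *For a suitable sequence $(L_s)$, the space $X$ is reflexive, has a 1-symmetric basis, and is not isomorphic to $\ell_2$. Moreover:*

(a) *Every subspace of $X$ is isomorphic to a complemented subspace of $X$, with a uniform constant. In particular, every subspace of $X$ has l.u.st.*

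(b) *$X\oplus Y$ is isomorphic to $X$ for every subspace $Y$ of $X$.*

(c) *Every subspace of $X$ is either isomorphic to $X$ or asymptotically Hilbertian.*

Part (a) should be compared with the theorem of Lindenstrauss and Tzafriri ([10]) that a space all of whose subspaces are complemented is isomorphic to a Hilbert space. The closest earlier results are due to Johnson and Szankowski ([7]), who continued work of Johnson ([6]). They found a non-Hilbertian space with a symmetric basis all of whose subspaces have the approximation property. They also found a second non-Hilbertian space which contains a complemented copy of each of its subspaces. Neither result gives unconditional structure in all subspaces. We follow them in using an extremely slow departure from Hilbert space. We do not decide whether every subspace of $X$ has an unconditional basis; see Remark 4.4.

In Section 1 we show that a positive contraction on $\ell_2^M$ can be imitated, on vectors of small $\ell_1$ norm, by one which is also bounded on $\ell_1^M$ independently of $M$. In Section 2 we define $X$ and an auxiliary space $U$. Section 3 contains the main argument, which concerns finite dimensional subspaces. The Theorem is deduced in Section 4.

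The idea is the following. Let $E\subset X$ be finite dimensional. The orthogonal projection onto $E$ may have large norm on $X$, so we approach it gradually through contractions $P_s=I-Q_s$, one for each level $s$ of (1). These are chosen from the top level down, by a Riccati recursion which yields the Hardy inequality
$$\sum_s2^s|Q_sy_{s-1}|^2\le C\|y\|^2,\qquad y\in E.\tag{2}$$
Here $y_s$ denotes the partial sums of a nearly optimal decomposition of $y$. What $P_s$ removes is supplied by a new copy of the coordinates, as in the Sz.-Nagy dilation of a contraction ([13]). This gives a bounded map from $U$ onto $E$. To estimate its adjoint one would need (2) with $Q_s^{1/2}$ in place of $Q_s$. We therefore construct another right inverse, whose increments are controlled by $Q_s$ itself.

## 1. Localization of positive contractions

### A. Preliminaries

**Notation.** Scalars are real and subspaces are closed. For a matrix $T$, we denote by $\|T\|_2$ and $\|T\|_1$ its operator norms with respect to the Euclidean and the $\ell_1$ norms, and by $\nu(T)$ its trace class norm. A *positive contraction* is a symmetric matrix with spectrum in $[0,1]$.

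We call $Y$ a *$C$-retract* of $Z$ if there are operators $J:Y\to Z$ and $S:Z\to Y$ with $SJ=I_Y$ and $\|S\|\|J\|\le C$. Thus the retracts of $Z$ are the spaces isomorphic to complemented subspaces of $Z$.

### B. The localization

**1.1 Proposition.** *For every $\eta>0$ there is an integer $\Lambda(\eta)\ge1$ with the following property. For every $M$ and every positive contraction $A$ on $\mathbf R^M$, there are commuting positive contractions $P,\Sigma$ with $P^2+\Sigma^2=I$ such that, for $Q=I-P$ and all $x$,*

(i) $\|P\|_1,\ \|Q\|_1,\ \|\Sigma\|_1\le\Lambda(\eta)$;

(ii) $|\langle(A-Q)x,x\rangle|\le\eta\|x\|_1^2$;

(iii) $|Qx|^2\le\langle Ax,Qx\rangle+\eta\|x\|_1^2$.

The first lemma gives (i) and (ii). The second allows us to obtain (iii) by averaging.

**1.2 Lemma.** *For every $\delta>0$ there is $\kappa(\delta)\ge1$ such that, for every $M$ and every positive contraction $A$ on $\mathbf R^M$, there is a positive contraction $B$ with $\|B\|_1\le\kappa(\delta)$ and $\max_{k,l}|A_{kl}-B_{kl}|\le\delta$.*

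*Proof:* Passing to $T=2A-I$, it suffices to prove the same statement for symmetric matrices of norm at most one.

Fix an integer $m\ge2$ with $4/m\le\delta$. Choose a polynomial $p$ such that $|p(t)|\le1$ and $|t|-tp(t)\le m^{-2m-1}$ on $[-1,1]$. Let $\kappa$ be the sum of the absolute values of its coefficients. The set $\mathcal C$ of symmetric $T'$ with $\|T'\|_2\le1$ and $\|T'\|_1\le\kappa$ is compact and convex. Since $\operatorname{tr}(GT)\le\nu(G)$, the Hahn–Banach theorem reduces the lemma to the following.

**Claim.** *If $G$ is symmetric and $\sum_{k,l}|G_{kl}|\le1$, then $\operatorname{tr}(GT')\ge\nu(G)-4/m$ for some $T'\in\mathcal C$.*

Put $d_k=\sum_l|G_{kl}|$. We may discard the indices with $d_k=0$. For $a\in\{0,\dots,m-1\}$, partition the indices into the classes
$$\{k:\ m^{2(a+jm)}\le d_k<m^{2(a+(j+1)m)}\},\qquad j\in\mathbf Z.$$
Call a pair $(k,l)$ *balanced* if $m^{-2}\le d_k/d_l\le m^2$. A balanced pair joins two different classes for at most one value of $a$. So we can fix $a$ such that the sum of $|G_{kl}|$ over the balanced pairs joining different classes is at most $1/m$.

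Write $G=G_0+G_1+G_2+G_2^*$. Here $G_0$ is the block diagonal part, $G_1$ consists of the balanced entries outside the blocks, and $G_2$ consists of the entries outside the blocks with $d_k<d_l/m^2$. Then $\nu(G_1)\le1/m$. In the $l$-th column of $G_2$, the absolute values of the entries are at most $d_l/m^2$ and their sum is at most $d_l$. This column therefore has Euclidean norm at most $d_l/m$, and $\nu(G_2)\le1/m$. Hence $\nu(G)\le\nu(G_0)+3/m$.

Let $F$ be a class, with $bm^{-2m}\le d_k<b$ for $k\in F$, and let $G_F$ be the corresponding block. Then $\|G_F\|_2\le\|G_F\|_1\le b$. Let $T'$ be block diagonal with blocks $p(G_F/b)$. Then $T'\in\mathcal C$, and by diagonalizing $G_F$ we get
$$\nu(G_F)-\operatorname{tr}\big(G_F\,p(G_F/b)\big)\le(\#F)\,b\,m^{-2m-1}\le\frac1m\sum_{k\in F}d_k.$$
Summing over the classes gives $\operatorname{tr}(GT')=\operatorname{tr}(G_0T')\ge\nu(G_0)-1/m$. The Claim follows. $\Box$

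**1.3 Lemma.** *For every $\eta>0$ there are $n\in\mathbf N$ and $\delta>0$ with the following property. Suppose that $u,u_1,\dots,u_n$ lie in the unit ball of a Hilbert space and $|\langle u_i,u_j-u\rangle|\le\delta$ for $i<j$. Then $\bar u=\frac1n\sum_ju_j$ satisfies $|\bar u|^2\le\langle u,\bar u\rangle+\eta$.*

*Proof:* Choose $n$ with $3n^{-1/2}<\eta$. We may assume that the vectors lie in $\mathbf R^{n+1}$. By compactness it is then enough to prove the inequality with $3n^{-1/2}$ in place of $\eta$ when $\delta=0$.

Let $\pi_j$ be the orthogonal projection onto the span of $\{u_i:i<j\}$. The hypothesis says that $\pi_ju_j=\pi_ju$. The vectors $u_j-\pi_ju_j$ are mutually orthogonal and have norm at most one. So $\bar u=\Pi u+v$, where $\Pi=\frac1n\sum\pi_j$ is a positive contraction and $|v|\le n^{-1/2}$. Therefore
$$\langle\bar u,\bar u-u\rangle=\langle\Pi u,\Pi u-u\rangle+\langle\Pi u,v\rangle+\langle v,\bar u-u\rangle\le3n^{-1/2}.\qquad\Box$$

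**Proof of Proposition 1.1.** It suffices to obtain (ii) and (iii) for $\|x\|_1\le1$, with $4\eta$ in place of $\eta$. Take $n,\delta$ from Lemma 1.3 and put
$$\delta_1=\eta,\qquad\delta_j=\min\{\eta,\ \delta/\max_{i<j}\kappa(\delta_i)\}.$$
Let $B_j$ be given by Lemma 1.2 for $A$ and $\delta_j$, and let $B=\frac1n\sum_{j\le n}B_j$. Then $|\langle(A-B)x,x\rangle|\le\eta$. For $i<j$ we have
$$|\langle B_ix,(B_j-A)x\rangle|\le\delta_j\|B_ix\|_1\le\delta.$$
So Lemma 1.3 gives $|Bx|^2\le\langle Ax,Bx\rangle+\eta$.

Choose a polynomial $c$ with $0\le c(t)\le\pi/2$ and $|1-\cos c(t)-t|\le\eta$ on $[0,1]$. A Bernstein polynomial of $\arccos(1-t)$ will do. Put $P=\cos c(B)$ and $\Sigma=\sin c(B)$. Then $\|Q-B\|_2\le\eta$, which gives (ii) and (iii). Finally, $\|P\|_1$ and $\|\Sigma\|_1$ are at most $\exp\|c(B)\|_1$, and this is bounded in terms of $\eta$ alone. $\Box$

## 2. The space $X$

**Definition of $X$ and $U$.** Let $L_0=K_0=1$. For $s\ge1$, choose successively an integer $L_s\ge4^sK_{s-1}L_{s-1}^2$ and
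$$\eta_s=4^{-s-1}L_s^{-2},\qquad\Lambda_s=\Lambda(\eta_s),\qquad K_s=3\Lambda_s^3K_{s-1}.$$
Notice that $\sum_{t\le s}L_t\le2L_s$. Put $p_s(f)^2=|f|^2+L_s^{-2}\|f\|_1^2$.

Consider finitely supported vectors on $\{0,1,2,\dots\}\times\mathbf N$, and call $\{r\}\times\mathbf N$ the *$r$-th row*. A *decomposition* of $z$ is a finite sum $z=\sum_sf_s$ in which $f_s$ is supported in the rows $0,\dots,s$. Its *cost* is $(\sum_s2^sp_s(f_s)^2)^{1/2}$. Let $\|z\|$ be the infimum of the costs, and let $U$ be the completion under this norm.

The unit vectors form a 1-unconditional basis of $U$, and in computing $\|z\|$ we may assume that ${\rm supp}\,f_s\subset{\rm supp}\,z$. The space $X$ is the closed span of row $0$. Its norm is (1), and its basis $(e_k)$ is 1-symmetric.

A decomposition of cost at most $c$ satisfies
$$\sum_s2^s|f_s|^2\le c^2,\qquad\|f_s\|_1\le cL_s,\qquad\sum_{s\ge t}|f_s|\le\sqrt2\,2^{-t/2}c.\tag{3}$$
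In particular, $|z|\le\sqrt2\|z\|$. The next lemma is an approximate converse.

**2.1 Lemma.** *If a decomposition $z=\sum g_s$ satisfies $\sum2^s|g_s|^2\le C^2$ and $\|g_s\|_1\le4CK_sL_s^2$ for all $s$, then $\|z\|\le3C$.*

*Proof:* We have $\|g_s\|_1\le C2^{-s}L_{s+1}$. Moving $g_s$ to the index $s+1$ gives
$$\|z\|^2\le\sum_s2^{s+1}(|g_s|^2+C^24^{-s})\le6C^2.\qquad\Box$$

**2.2 Lemma.** *Let $x^1,\dots,x^k\in X$ have finite disjoint supports.*

(a) $\sum\|x^i\|^2\le\|\sum x^i\|^2$.

(b) *If $t\ge1$ and $k\le4^t$, then $\|\sum x^i\|^2\le8\sum\|x^i\|^2+2^{t+1}\sum|x^i|^2$.*

(c) *If $\|x^i\|\le1$ for all $i$, then $\|\sum a_ix^i\|\le9\|\sum a_ie_i\|$ for all scalars $a_i$.*

*Proof:* (a) Restrict a decomposition of $\sum x^i$ to the supports of the $x^i$.

For (b) and (c), take decompositions $x^i=\sum_sf^i_s$ of cost $c_i$ with ${\rm supp}\,f^i_s\subset{\rm supp}\,x^i$.

(b) For $s\ge t$ put $F_{s+1}=\sum_if^i_s$. Since $k\le(L_{s+1}/L_s)^2$, we have $p_{s+1}(F_{s+1})^2\le\sum_ip_s(f_s^i)^2$. So these terms contribute at most $2\sum c_i^2$ to the square of the cost.

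Put $u^i=\sum_{s<t}f_s^i$ and $F_t=\sum_iu^i$. By (3), $\|u^i\|_1\le2L_{t-1}c_i$ and $|u^i|\le|x^i|+\sqrt2\,2^{-t/2}c_i$. Hence
$$2^tp_t(F_t)^2\le2^{t+1}\sum|x^i|^2+\big(4+2^{t+2}kL_{t-1}^2L_t^{-2}\big)\sum c_i^2\le2^{t+1}\sum|x^i|^2+6\sum c_i^2.$$
Adding the two estimates proves (b).

(c) By homogeneity and continuity we may assume that $c_i\le1$ and that $a=\sum a_ie_i$ has a decomposition $\sum_ta^t$ of cost at most one. Then $\sum a_ix^i=\sum_mg_m$, where
$$g_m=\sum_i\Big(\sum_{t\le m}a^t_i\Big)f_m^i+\sum_ia_i^m\Big(\sum_{s<m}f^i_s\Big)=g'_m+g''_m.$$
By (3), the numbers $b_i=\sum_t|a_i^t|$ satisfy $\sum b_i^2\le2$. So $\sum2^m|g'_m|^2\le2$. Also $|g''_m|^2\le2|a^m|^2$, so $\sum2^m|g''_m|^2\le2$. Finally, $\|g_m\|_1\le4L_m^2$. Apply Lemma 2.1 with $C=3$. $\Box$

**2.3 Proposition.** (a) *If $(x_n)$ is bounded in $X$ and $\|x_n\|_\infty\to0$, then $|x_n|\to0$.*

(b) *$X$ is reflexive and is not isomorphic to $\ell_2$.*

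*Proof:* (a) Pair $x$ with the terms of a decomposition of $x$. By (3), for every $t\ge1$,
$$|x|^2\le2L_{t-1}\|x\|\,\|x\|_\infty+2^{1-t/2}\|x\|^2.$$
This implies (a).

(b) By Lemma 2.2(a), no normalized block sequence is equivalent to the basis of $c_0$. By Lemma 2.2(b), a sum of $k=4^t$ normalized blocks has norm $O(k^{3/4})$, so no such sequence is equivalent to the basis of $\ell_1$. James's theorem ([11], I.1.c.12) shows that $X$ is reflexive.

Applying (a) to the normalizations of $\sum_{k\le n}e_k$ gives $n^{-1/2}\|\sum_{k\le n}e_k\|\to\infty$. This is impossible for a seminormalized unconditional basis of a Hilbert space. It is also impossible in a weak Hilbert space ([12]). $\Box$

**2.4 Lemma.** *$U$ and $X\oplus\ell_2$ are retracts of $X$.*

*Proof:* Choose disjoint sets $B_{r,k}\subset\mathbf N$ with $\#B_{r,k}=L_r^2$, and put $Ve_{r,k}=L_r^{-1}\mathbf 1_{B_{r,k}}$. Then $V$ is a Euclidean isometry, so $V^*V=I$. If $z=\sum f_s$ has cost at most one, then $\|Vf_s\|_1\le L_s^2$. So $\|V:U\to X\|\le3$ by Lemma 2.1.

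Now let $x=\sum f_s\in X$ have cost at most one. Let $a_s$ be the restriction of $V^*f_s$ to the rows $0,\dots,s$. Let $b_r$ be the restriction of $V^*\sum_{s<r}f_s$ to row $r$, with $b_0=0$. Then $V^*x=\sum_s(a_s+b_s)$ is a decomposition, and
$$|a_s|\le|f_s|,\qquad\|a_s\|_1\le L_s,\qquad|b_r|\le\|b_r\|_1\le2L_{r-1}/L_r\le2\cdot4^{-r}.$$
Lemma 2.1 gives $\|V^*:X\to U\|\le6$. So $U$ is a retract of $X$.

Finally, let $z=\sum_{r\ge1}\alpha_re_{r,1}$. Taking $f_r=\alpha_re_{r,1}$ gives $\|z\|^2\le2\sum2^r\alpha_r^2$. For an arbitrary decomposition we have $\alpha_r=\sum_{s\ge r}f_s(r,1)$, and the Cauchy–Schwarz inequality gives $\sum2^r\alpha_r^2\le2\sum2^s|f_s|^2$. Thus these coordinates span a copy of $\ell_2$. Together with row $0$, they span a complemented copy of $X\oplus\ell_2$ in $U$. $\Box$

## 3. The finite dimensional subspaces of $X$

The Theorem rests on the following statement.

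**3.1 Proposition.** *For every $M$, every subspace $E$ of $\langle e_1,\dots,e_M\rangle\subset X$ is a $10^4$-retract of the span of finitely many unit vectors of $U$.*

We first define the operators and establish their algebraic properties (Lemma 3.2). We then estimate the embedding (Lemma 3.3) and its left inverse (Lemma 3.4).

Identify $\langle e_1,\dots,e_M\rangle$ with $\mathbf R^M$. Choose $R\ge1$ with $L_R^2\ge(R+1)M$. Let $U_0$ be the span of the $e_{r,k}$ with $r\le R$ and $k\le M$. We write its elements by rows, $z=(z_0,\dots,z_R)$, with $z_r\in\mathbf R^M$.

Every $z\in U_0$ with $\|z\|<1/2$ has a decomposition in $U_0$ of the form
$$z=\sum_{s=0}^Rf_s,\qquad\sum_s2^s|f_s|^2\le1,\qquad\|f_s\|_1\le L_s.\tag{4}$$
To see this, take a decomposition of cost less than $1/2$ and add together its terms of index $s\ge R$. Then use the Cauchy–Schwarz inequality and the fact that $\|f\|_1\le L_R|f|$ on $U_0$. If $z$ lies in row $0$, the $f_s$ may be taken in row $0$.

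**Definition of the operators.** Let $A_R=Q_{R+1}$ be the orthogonal projection of $\mathbf R^M$ onto $E^\perp$. For $s=R,R-1,\dots,1$, apply Proposition 1.1 to $A_s$ and $\eta_s$ to obtain $P_s,Q_s,\Sigma_s$, and put
$$A_{s-1}=\Sigma_s^2=2Q_s-Q_s^2.\tag{5}$$
This is again a positive contraction. The identity $A_s=2Q_{s+1}-Q_{s+1}^2$ holds for $s=R$ as well. So
$$|A_sx|\le2|Q_{s+1}x|,\qquad0\le s\le R.\tag{6}$$

Define $S_s:U_0\to\mathbf R^M$ and $J_s:\mathbf R^M\to U_0$ by $S_0z=z_0$, $J_0=S_0^*$ and, for $1\le s\le R$,
$$S_sz=P_sS_{s-1}z+\Sigma_sz_s,\qquad J_s=J_{s-1}P_s+S_s^*\Sigma_s^2.$$
The vector $S_sz$ depends only on the rows $0,\dots,s$, and $J_s$ takes its values in these rows. Finally, put
$$J=J_R|_E,\qquad S=(I-A_R)S_R.$$

**3.2 Lemma.** *For $0\le s\le R$ the following hold.*

(a) *$S_sS_s^*=I$ and $S_sJ_s=I$. In particular, $\|S_s\|_2\le1$, $S$ maps $U_0$ into $E$, and $SJ=I_E$.*

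(b) *$\|S_s\|_1,\ \|S_s^*\|_1,\ \|J_s\|_1\le K_s$.*

(c) *$\|J_s\|_2\le2$.*

(d) *$|(J_s-J_{s-1})x|\le4|Q_sx|$ if $s\ge1$.*

*Proof:* (a) By induction, $S_sS_s^*=P_s^2+\Sigma_s^2=I$. Also $S_sJ_{s-1}=P_s$, since $J_{s-1}$ vanishes in row $s$. Hence $S_sJ_s=P_s^2+\Sigma_s^2=I$.

(b) By induction, $\|S_s\|_1$ and $\|S_s^*\|_1$ are at most $2\Lambda_sK_{s-1}$. Then $\|J_s\|_1\le(\Lambda_s+2\Lambda_s^3)K_{s-1}\le K_s$.

(c) Fix $z$, and put $u_t=S_tz$ and $o_t=\Sigma_tu_{t-1}-P_tz_t$. Since $P_t$ and $\Sigma_t$ commute,
$$|u_t|^2+|o_t|^2=|u_{t-1}|^2+|z_t|^2.$$
So $\sum_{t\ge1}|o_t|^2\le|z|^2$. Define $z'$ by $z'_0=z_0$ and $z'_t=\Sigma_tu_t=z_t+P_to_t$. Then $|z'|\le2|z|$. The recursion $J_t^*z=P_tJ_{t-1}^*z+\Sigma_tz'_t$ shows that $J_s^*z=S_sz'$. Thus $|J_s^*z|\le2|z|$.

(d) We have $J_s-J_{s-1}=\big(S_s^*(I+P_s)-J_{s-1}\big)Q_s$. Apply (a) and (c). $\Box$

**3.3 Lemma.** $\|J:E\to U_0\|\le132$.

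*Proof:* Let $y\in E$ with $\|y\|<1/2$, and decompose $y$ in row $0$ as in (4). Put $y_s=f_0+\dots+f_s$, so that $\|y_s\|_1\le2L_s$. Set
$$W_s=2^s\langle A_sy_s,y_s\rangle,\qquad H^2=\sum_{s=1}^R2^s|Q_sy_{s-1}|^2.$$
Then $W_0\ge0$. Also $W_R=0$, because $y_R=y\in E$. By (5),
$$W_{s-1}+2^{s-1}|Q_sy_{s-1}|^2=2^s\langle Q_sy_{s-1},y_{s-1}\rangle.$$
The positivity of $Q_s$ and Proposition 1.1(ii) give
$$\langle Q_sy_{s-1},y_{s-1}\rangle\le\langle Q_sy_s,y_s\rangle+2|Q_sy_{s-1}||f_s|\le\langle A_sy_s,y_s\rangle+4\eta_sL_s^2+2|Q_sy_{s-1}||f_s|.$$
Therefore
$$W_{s-1}+2^{s-1}|Q_sy_{s-1}|^2\le W_s+2^{-s}+2^{s+1}|Q_sy_{s-1}||f_s|.$$
Sum over $s$ and use the Cauchy–Schwarz inequality. We get $H^2/2\le1+2H$, so $H\le5$. This is the Hardy inequality (2).

Now $Jy=\sum_{s=0}^Rd_s$, where $d_0=J_0f_0$ and
$$d_s=J_sy_s-J_{s-1}y_{s-1}=J_sf_s+(J_s-J_{s-1})y_{s-1}.$$
The vector $d_s$ is supported in the rows $0,\dots,s$. By Lemma 3.2, $\|d_s\|_1\le4K_sL_s$ and $|d_s|\le2|f_s|+4|Q_sy_{s-1}|$. Hence $(\sum2^s|d_s|^2)^{1/2}\le2+4H\le22$. Lemma 2.1 gives $\|Jy\|\le66$. $\Box$

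**3.4 Lemma.** $\|S:U_0\to E\|\le54$.

*Proof:* Let $z\in U_0$ with $\|z\|<1/2$, and decompose it as in (4). Put
$$w_s=S_s(f_0+\dots+f_s),\qquad h_s=S_sf_s.$$
Since $f_0,\dots,f_{s-1}$ vanish in row $s$, we have $w_s=P_sw_{s-1}+h_s$. Moreover, $|h_s|\le|f_s|$ and $\|w_{s-1}\|_1\le2K_{s-1}L_{s-1}\le L_s$. Set
$$V_s=2^s\langle A_sw_s,w_s\rangle,\qquad G^2=\sum_{s=0}^R2^s|Q_{s+1}w_s|^2.$$

Fix $1\le s\le R$ and write $x=w_{s-1}$. By Proposition 1.1(ii), (iii) and by (5),
$$\begin{aligned}
\langle A_sP_sx,P_sx\rangle&=\langle A_sx,x\rangle-2\langle A_sx,Q_sx\rangle+\langle A_sQ_sx,Q_sx\rangle\\
&\le\langle Q_sx,x\rangle-|Q_sx|^2+3\eta_sL_s^2\\
&=\tfrac12\langle A_{s-1}x,x\rangle-\tfrac12|Q_sx|^2+3\eta_sL_s^2.
\end{aligned}$$
On the other hand, by (6),
$$\begin{aligned}
\langle A_sw_s,w_s\rangle&=\langle A_sP_sx,P_sx\rangle+2\langle A_sw_s,h_s\rangle-\langle A_sh_s,h_s\rangle\\
&\le\langle A_sP_sx,P_sx\rangle+4|Q_{s+1}w_s||f_s|.
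\end{aligned}$$
Combining the two estimates, we obtain
$$V_s+2^{s-1}|Q_sw_{s-1}|^2\le V_{s-1}+2^{-s}+2^{s+2}|Q_{s+1}w_s||f_s|.$$
We have $V_0\le1$. Also $V_R=2^R|Q_{R+1}w_R|^2$, because $A_R=Q_{R+1}$ is a projection. Summing over $s$ gives $G^2\le2+4G$, so $G\le5$.

Finally, $Sz=w_R-Q_{R+1}w_R=\sum_{s=0}^{R+1}g_s$, where
$$g_0=h_0,\qquad g_s=h_s-Q_sw_{s-1}\quad(1\le s\le R),\qquad g_{R+1}=-Q_{R+1}w_R.$$
We have $(\sum2^s|g_s|^2)^{1/2}\le1+\sqrt2\,G\le9$. For $s\le R$ we have $\|g_s\|_1\le K_sL_s+\Lambda_sL_s\le2K_sL_s$. For the last term, $\|g_{R+1}\|_1\le\sqrt M\,|z|\le L_R$. Lemma 2.1 gives $\|Sz\|\le27$. $\Box$

Proposition 3.1 follows from Lemmas 3.2(a), 3.3 and 3.4.

Every finite dimensional subspace of $X$ is 2-isomorphic to one consisting of finitely supported vectors. So Proposition 3.1 already shows that *every subspace of $X$ has l.u.st., with constant at most $2\cdot10^4$.*

## 4. The infinite dimensional subspaces of $X$

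Fix a free ultrafilter $\mathcal U$ on $\mathbf N$. The ultrapower $X_{\mathcal U}$ is a Banach lattice. For $\gamma=(k_n)\in\mathbf N^{\mathbf N}/\mathcal U$, put $e_\gamma=(e_{k_n})_n$. Let $X_a$ be the closed span of the $e_\gamma$, and let
$$X_c=\{(x_n)\in X_{\mathcal U}:\ \lim_{\mathcal U}\|x_n\|_\infty=0\}.$$
By symmetry, every countably infinite set of the $e_\gamma$ spans an isometric copy of $X$.

We use the following classical fact ([11], II.1.b.12). A Banach lattice in which $\|\sum x^i\|^2$ is uniformly equivalent to $\sum\|x^i\|^2$, for disjoint elements $x^i$, is isomorphic to a Hilbert space.

**4.1 Lemma.** *$X_{\mathcal U}=X_a\oplus X_c$, and $X_c$ is isomorphic to a Hilbert space.*

*Proof:* For $x=(x_n)$ and $\gamma=(k_n)$, put $x(\gamma)=\lim_{\mathcal U}x_n(k_n)$. All finite partial sums of $\sum_\gamma x(\gamma)e_\gamma$ have norm at most $\|x\|$. By Lemma 2.2(a) the series converges, so it defines a norm one projection onto $X_a$. Choosing $k_n$ where $x_n$ attains its supremum norm shows that the kernel of this projection is $X_c$.

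The space $X_c$ is a closed sublattice. Disjoint elements $x^1,\dots,x^k$ of $X_c$ have representatives $(x_n^i)_n$ which are finitely and disjointly supported for each $n$. The estimate in the proof of Proposition 2.3(a) gives $\lim_{\mathcal U}|x_n^i|=0$. So Lemma 2.2(a), (b) yields
$$\sum\|x^i\|^2\le\Big\|\sum x^i\Big\|^2\le8\sum\|x^i\|^2.$$
The fact quoted above completes the proof. $\Box$

**4.2 Theorem.** *There is a constant $C$ such that every subspace $Y$ of $X$ is a $C$-retract of $X$. Moreover, $X\oplus Y$ is isomorphic to $X$.*

*Proof:* Let $(E_n)$ be an increasing sequence of finite dimensional subspaces with dense union in $Y$. By Proposition 3.1 and Lemma 2.4, there are operators $\mathsf J_n:E_n\to X$ and $\mathsf S_n:X\to E_n$ with
$$\mathsf S_n\mathsf J_n=I,\qquad\|\mathsf S_n\|\le1,\qquad\|\mathsf J_n\|\le C_0,$$
where $C_0$ is an absolute constant.

Define $\mathsf J:Y\to X_{\mathcal U}$ by $\mathsf Jy=(\mathsf J_ny)_n$ on $\bigcup E_n$, and extend it by continuity. Define $\mathsf S:X_{\mathcal U}\to Y$ by letting $\mathsf S((x_n))$ be the weak limit of $\mathsf S_nx_n$ along $\mathcal U$. This limit exists because $X$ is reflexive. Then $\mathsf S\mathsf J=I_Y$.

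The range of $\mathsf J$ is separable. It therefore lies in the sum of the span of countably many $e_\gamma$ and a separable subspace of $X_c$. By Lemma 4.1, $Y$ is a retract of $X\oplus\ell_2$, with a constant independent of $Y$. Lemma 2.4 gives the first assertion.

For the second we use Pełczyński's decomposition method. By symmetry we may regard $X$ as a space of sequences indexed by $\mathbf N\times\mathbf N$. Let $\widetilde Y$ be the subspace of those elements all of whose rows belong to $Y$. Splitting off the first row gives $\widetilde Y\cong Y\oplus\widetilde Y$. By the first assertion, $X\cong\widetilde Y\oplus W$ for some $W$. Hence
$$X\cong Y\oplus\widetilde Y\oplus W\cong Y\oplus X.\qquad\Box$$

Recall that $Y$ is *asymptotically Hilbertian* if there is a constant $C$ such that, for every $n$, some finite codimensional subspace of $Y$ has all its $n$-dimensional subspaces $C$-isomorphic to $\ell_2^n$.

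**4.3 Theorem.** *Let $Y$ be a subspace of $X$. If the inclusion of $Y$ into $c_0$ is not compact, then $Y$ is isomorphic to $X$. If it is compact, then $Y$ is asymptotically Hilbertian.*

*Proof:* Suppose that the inclusion is not compact. By reflexivity, the unit ball of $Y$ contains a weakly null sequence $(y_i)$ with $\inf\|y_i\|_\infty>0$. After passing to a subsequence, $(y_i)$ is an arbitrarily small perturbation of a block sequence $(x^i)$ with $\|x^i\|\le1$ and $|x^i(k_i)|\ge\delta$. Here $k_i\in{\rm supp}\,x^i$, and $\delta>0$ is fixed. By symmetry and Lemma 2.2(c),
$$\delta\Big\|\sum a_ie_i\Big\|\le\Big\|\sum a_ix^i\Big\|\le9\Big\|\sum a_ie_i\Big\|.$$
Consequently, $x\mapsto\sum_ix(k_i)\,x^i/x^i(k_i)$ is a projection of norm at most $9/\delta$ onto the closed span of $(x^i)$. By the principle of small perturbations, $Y$ contains a complemented copy of $X$. So $Y\cong X\oplus W$ for a subspace $W$ of $Y$, and Theorem 4.2 gives $Y\cong X$.

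Suppose now that the inclusion is compact. Then there are finite codimensional subspaces $Y_j$ of $Y$ on which $\|y\|_\infty\le\|y\|/j$. Let $D$ be such that $X_c$ is $D$-isomorphic to a Hilbert space, and fix $n$. Suppose that every $Y_j$ contained an $n$-dimensional subspace at distance greater than $2D$ from $\ell_2^n$. The ultraproduct of these subspaces would be an $n$-dimensional subspace of $X_c$ at distance at least $2D$ from $\ell_2^n$. This is impossible. $\Box$

The Theorem of the Introduction follows from Proposition 2.3 and Theorems 4.2 and 4.3.

**4.4 Remark.** We have not settled whether a space all of whose subspaces have an unconditional *basis* must be isomorphic to $\ell_2$. For the space $X$, Theorem 4.3 leaves only the asymptotically Hilbertian subspaces in doubt. If these all have unconditional bases, then $X$ is a counterexample to that question as well. If one of them does not, then by Theorem 4.2 the symmetric space $X$ has a complemented subspace without an unconditional basis. In either case, a positive answer cannot be obtained by producing subspaces without l.u.st., which is the method of [8] and [9].
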